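\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cube}{\{-1,1\}^n}
\DeclareMathOperator{\E}{\mathbb{E}}
\let\Pr\relax
\DeclareMathOperator{\Pr}{\mathbb{P}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\depth}{depth}

\begin{document}
\title{Polynomial Threshold Functions:\\ Resolvents and Bounded Independence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Ben-Eliezer, Lovett and Yadin that
bounded independence fools thresholds of low-degree polynomials in a few linear
functions. The proof makes no use of the linear functions, and so it gives more:
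$(d/\eps)^{O(d)}$-wise independence $\eps$-fools every degree-$d$ polynomial
threshold function on the boolean cube.

The main step is to approximate the resolvent $1/(f-\ii s)$ of a polynomial $f$,
rather than its sign. The error of such an approximation is controlled at every
point by a low-degree polynomial, so an estimate under the uniform distribution
carries over to all $k$-wise independent distributions.

The only result that we use without proof is the hypercontractive inequality.
\end{abstract}

\section{Introduction}

A degree-$d$ \emph{polynomial threshold function} (PTF) is a function
$h:\cube\to\{-1,1\}$ of the form
$$
h(x)=\sgn(f(x)),
$$
where $f$ is a real polynomial of degree at most $d$. The value $\sgn(0)$ may be
fixed to be either $1$ or $-1$. Ben-Eliezer, Lovett and Yadin~\cite{BLY} proved
two theorems about this model. Our subject is the first of them, on
pseudorandomness. The second is recovered along the way.

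\paragraph{Fooling PTFs by bounded independence}
Let $U$ be the uniform distribution on $\cube$. A distribution $K$ on $\cube$ is
\emph{$k$-wise independent} if every set of at most $k$ coordinates is uniform
under $K$. We say that $k$-wise independence \emph{$\eps$-fools} $h$ if all such
$K$ satisfy
$$
\bigl|\Pr_K[h=1]-\Pr_U[h=1]\bigr|\le\eps .
$$
For halfspaces, the case $d=1$, Diakonikolas et al.~\cite{DGJSV} showed that
$k=\tilde O(\eps^{-2})$ is enough. The theorem of~\cite{BLY} allows any degree,
provided that $f$ is a polynomial in a few linear functions. We prove it without
this restriction.

\begin{thm}\label{thm:main}
Let $d\ge1$ and $0<\eps\le1/2$. Every degree-$d$ PTF on $\cube$ is $\eps$-fooled
by $k$-wise independence for $k=(d/\eps)^{O(d)}$.
\end{thm}

In the next statement $wt(p)$ is the $\ell_1$ norm of the non-constant
coefficients of $p$.

\begin{cor}[Theorem 1 in~\cite{BLY}]\label{cor:bly}
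Let $f=p(g_1,\ldots,g_m)$, where $p$ has degree $d$ and the $g_j$ are linear
functions with $\E_U[g_j^2]=1$. Then $\sgn(f-t)$ is $\eps$-fooled by $k$-wise
independence, for all $t\in\R$, with
$$
k=\exp\bigl(O(d/\eps)^d\bigr)
 +\mathrm{poly}\bigl((\log m\cdot d/\eps)^d,\,m,\,wt(p)\bigr).
$$
\end{cor}

Indeed, $f-t$ has degree at most $d$, and
$(d/\eps)^{Cd}\le\exp(Cd^2/\eps)\le\exp(C(d/\eps)^d)$. Thus the first summand
already suffices.

\paragraph{Approximation by PTFs}
Two of our three lemmas also give the second theorem of~\cite{BLY}. Here
$\Inf_j(g)$ is the probability that $g$ changes its value when the $j$-th bit of
a uniform input is flipped.

\begin{thm}\label{thm:approx}
There is an absolute constant $c>0$ with the following property. If
$g:\cube\to\{-1,1\}$ has $N\ge2$ variables with $\Inf_j(g)\ge\sigma$, then every
degree-$d$ PTF $h$ satisfies
$$
\Pr_U[h=g]\le 1-\frac{\sigma}{2}+3dN^{-c/d}.
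$$
\end{thm}

Since $N^{-c/d}=(N^{8c})^{-1/(8d)}\le(8c\ln N)^{-1/(8d)}$, taking $N=n^\alpha$
gives the error term $O(d/(\alpha\log n)^{1/(8d)})$ of~\cite[Theorem 2]{BLY}.
Theorem~\ref{thm:approx} is included for completeness and is not new. It also
follows from bounds on average sensitivity~\cite{DHKMRST}, and the recent
bound of~\cite{OpenAI} gives the better error term $O(d/\sqrt N)$.

\subsection{Tools}

\paragraph{Resolvents.}
For any polynomial $q$, any $s>0$ and any point of the cube,
\begin{equation}\label{eq:key}
\Bigl|\frac1{f-\ii s}-q\Bigr|\le\frac{|1-(f-\ii s)q|}{s},
\end{equation}
because $f$ is real and so $|f-\ii s|\ge s$. The square of the right-hand side is
a polynomial. If $q$ has low degree, this square has the same mean under $K$ as
under $U$. So it is enough to make $1-(f-\ii s)q$ small in $L_2(U)$, and a
truncated Fourier expansion does this (Lemma~\ref{lem:resolvent}). An integral
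over $s$ then turns the resolvent into a smooth version of $\sgn(f)$.

This one step replaces the approximation theory in~\cite{BLY}: the
multidimensional Jackson theorem, the smoothing of the sign near a zero set, the
growth bounds outside a box and the estimates on tail moments. It also explains
why no decomposition of $f$ is needed.

Inequality~\eqref{eq:key} is borrowed from the classical moment problem, where it
underlies M.~Riesz's criterion for determinacy; see~\cite{Akhiezer}, and
\cite{Fuglede} for several variables. Squaring an $L_2$ error to obtain a
pointwise bound is also the device of Bazzi, Razborov and
Braverman~\cite{Bazzi,Razborov,Braverman} for circuits. What we add is the use
of~\eqref{eq:key} for PTFs, with a choice of $q$ whose degree does not depend on $n$.

\paragraph{Decision trees and anti-concentration.}
The smooth version of the sign is accurate only if $f$ is rarely close to zero.
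Here we follow the plan of~\cite{DGJSV,BLY,DKN,MZ}. A shallow decision tree
reduces to polynomials with small influences (Lemma~\ref{lem:tree}), and these
are anti-concentrated (Lemma~\ref{lem:anti}). Both statements are of a known
kind, and we give a short direct proof of each.

Regularity lemmas like Lemma~\ref{lem:tree} appear in~\cite{BLY,DSTW,HKM}. Our
proof is a variant of the potential argument of~\cite{BLY} (see also~\cite{GKS}),
with a fourth moment bound that makes the depth linear in the inverse of the
influence threshold. Lemma~\ref{lem:anti} is usually deduced from the invariance
principle~\cite{MOO} and the Carbery--Wright inequality~\cite{CW}. We need only
Lindeberg's replacement argument for a resolvent, as in Chatterjee~\cite{Chatterjee},
and the rotation of two Gaussian vectors used by Kane~\cite{KaneGSA}. Another
elementary proof of Gaussian anti-concentration is due to Lovett~\cite{Lovett}.

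\subsection{Other related work}

Diakonikolas, Kane and Nelson~\cite{DKN} proved that $\tilde O(\eps^{-9})$-wise
independence fools degree-$2$ PTFs. Kane~\cite{KaneK} treated every degree for
$k$-wise independent \emph{Gaussians}, with $k=O_d(\eps^{-2^{O(d)}})$. Both proofs
decompose $f$ into pieces with good moment bounds, mollify in several variables
and estimate a Taylor remainder. Klivans, Stavropoulos and Vasilyan~\cite{KSV}
recently gave a simpler construction of sandwiching polynomials for PTFs of few
linear functions under the Gaussian measure. Like~\cite{BLY}, it rests on a
multivariate Jackson theorem, and its degree grows with the number of linear
functions. Slot, Tiegel and Wiedmer~\cite{STW} showed that in Gaussian space one
cannot in general approximate $\sgn(f)$ by a univariate polynomial in $f$. Our
approximator $q$ is not of that form.

Meka and Zuckerman~\cite{MZ} fool all degree-$d$ PTFs on the cube with seed
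length $\log n/\eps^{O(d)}$, by a generator that combines hashing with bounded
independence. We know of no earlier proof that bounded independence alone fools
all boolean PTFs of a degree $d\ge3$. We have not optimized the exponent in
Theorem~\ref{thm:main}, and for $d\le2$ the bounds of~\cite{DGJSV,DKN} are better.

Section~\ref{sec:prelim} fixes notation and proves the anti-concentration lemma.
Section~\ref{sec:tree} contains the decision tree and Theorem~\ref{thm:approx},
and Section~\ref{sec:fool} contains the resolvent estimate and
Theorem~\ref{thm:main}. All constants in $O(\cdot)$ are absolute.

\section{Preliminaries}\label{sec:prelim}

\subsection{Polynomials and influences}

We identify a real or complex function $f$ on the cube with its multilinear
expansion $\sum_S\hat f(S)\prod_{j\in S}x_j$. Norms are taken under $U$. If $K$ is
$k$-wise independent and $\deg f\le k$, then $\E_K f=\E_U f$.

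For real $f$ let $\Inf_j(f)=\|\partial_jf\|_2^2=\sum_{S\ni j}\hat f(S)^2$, which
agrees with the earlier definition when $f$ is boolean. Let
$I(f)=\sum_j\Inf_j(f)$. If $\deg f\le d$, then $I(f)\le d\|f\|_2^2$. We call $f$
\emph{$\tau$-regular} if $\Inf_j(f)\le\tau\|f\|_2^2$ for all $j$. In particular
all constants, including $0$, are $\tau$-regular.

\subsection{Decision trees}

A node $v$ of a decision tree fixes the variables queried above it, and $f|_v$ is
the resulting function of the other variables. A \emph{random leaf} is the leaf
reached by a uniform input. Suppose that the tree has depth at most $D$ and that
$K$ is $(k+D)$-wise independent. Then each leaf is reached with the same
probability under $K$ as under $U$. Moreover, conditioned on reaching it, the
unfixed variables are $k$-wise independent under $K$.

\subsection{Hypercontractivity}

For $0\le\rho\le1$, obtain $y$ from $x$ by flipping each bit independently with
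probability $(1-\rho)/2$. The noise operator is $T_\rho g(x)=\E_y[g(y)]$. It
multiplies $\hat g(S)$ by $\rho^{|S|}$. We use three standard forms of Bonami's
inequality~\cite[Chapter 9]{ODonnell}. Let $2\le p<\infty$, let $g$ be any function
on the cube, and let $f$ be real and multilinear of degree at most $d$. Then
\begin{align}
\|T_{1/\sqrt{p-1}}\,g\|_p&\le\|g\|_2,\label{eq:hc1}\\
\|f\|_p&\le(p-1)^{d/2}\|f\|_2,\label{eq:hc2}\\
\E[f(X)^4]&\le9^d\|f\|_2^4.\label{eq:hc3}
\end{align}
In~\eqref{eq:hc3} the coordinates of $X$ are independent, and each is either a
uniform sign or a standard Gaussian. Inequality~\eqref{eq:hc1} holds also for
complex $g$, since $|T_\rho g|\le T_\rho|g|$.

\subsection{Anti-concentration}

We measure how often $f$ is close to zero with the function
$$
b_\theta(u)=\frac{\theta^2}{u^2+\theta^2}=\theta\cdot\mathrm{Im}\,\frac1{u-\ii\theta}.
$$
Given $d\ge1$ and $0<\beta\le1/2$, set
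\begin{equation}\label{eq:param}
\gamma=\frac{\beta}{8d^2},\qquad
\theta=(\gamma/3)^{2d+1},\qquad
\tau=\frac{\beta\theta^4}{8d\cdot9^d}.
\end{equation}
Note that $1/\theta$ and $1/\tau$ are at most $(d/\beta)^{O(d)}$.

\begin{lem}\label{lem:anti}
If $f$ is a $\tau$-regular polynomial of degree at most $d$ with $\|f\|_2=1$, then
$\E_U[b_\theta(f)]\le\beta$.
\end{lem}

\begin{proof}
We first replace the bits by standard Gaussians, one at a time. At step $j$ write
$f-\ii\theta=A+\xi B$, where $\xi$ is the $j$-th coordinate, and $A$ and
$B=\partial_jf$ depend only on the other coordinates. Both $A$ and $A+\xi B$ have
imaginary part $-\theta$, and
$$
\frac1{A+\xi B}=\sum_{l=0}^3\frac{(-\xi B)^l}{A^{l+1}}+\frac{(\xi B)^4}{A^4(A+\xi B)}.
$$
A sign and a Gaussian have the same first three moments, and their fourth moments
are $1$ and $3$. By~\eqref{eq:hc3}, the step changes the mean of $b_\theta(f)$ by
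at most $4\E[B^4]/\theta^4\le4\cdot9^d\Inf_j(f)^2/\theta^4$. Since
$\sum_j\Inf_j(f)^2\le\tau d$, the total change is at most $\beta/2$.

It remains to show that $\E[b_\theta(f(G))]\le\beta/2$ for a standard Gaussian
vector $G$. Let $G'$ be an independent copy of $G$, and put
$P(\phi)=f(G\cos\phi+G'\sin\phi)$. For each $\phi$, the values $P(\phi)$ and
$P(\phi+\pi/2)$ are independent copies of $f(G)$, whose second moment is $1$.
Hence, for a uniform angle $\phi$,
\begin{equation}\label{eq:rot}
\E[b_\theta(f(G))]=\E_{G,G'}\E_\phi\bigl[b_\theta(P(\phi))\,P(\phi+\pi/2)^2\bigr].
\end{equation}
Fix $G,G'$ with $P\not\equiv0$. Then $P(\phi)=\sum_{|l|\le d}c_le^{\ii l\phi}$, so
$|P(\phi)|$ is a positive constant times a product of at most $2d$ factors
$|e^{\ii\phi}-\zeta_j|$ with $\zeta_j\in\mathbb C$.

If all these factors are at least $\gamma$, then passing from $\phi$ to
$\phi+\pi/2$ multiplies each by at most $1+2/\gamma\le3/\gamma$. The integrand
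in~\eqref{eq:rot} is then at most $\theta^2(3/\gamma)^{4d}\le\gamma$.

The other angles have probability at most $d\gamma$, because a disc of radius
$\gamma<1$ meets the unit circle in an arc of length at most $\pi\gamma$. For
these angles the integrand is at most
$\max P^2\le(2d+1)\sum_l|c_l|^2=(2d+1)\E_\phi[P^2]$, and the mean of this bound over
$G,G'$ is $2d+1$. Altogether~\eqref{eq:rot} is at most
$\gamma+d(2d+1)\gamma\le4d^2\gamma=\beta/2$.
\end{proof}

\section{Partial assignments and regular polynomials}\label{sec:tree}

This section shows that a few queries make a polynomial regular with high
probability.

\begin{lem}\label{lem:tree}
Let $f$ be a real polynomial of degree at most $d$, and let $0<\tau,\eps\le1/2$.
There is a decision tree of depth $O(d\,9^d\,\tau^{-1}\log(1/\eps))$ such that
$f|_\ell$ is $\tau$-regular with probability at least $1-\eps$ over a random leaf
$\ell$.
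\end{lem}

The lemma is proved in Subsection~\ref{sub:tree}. We first deduce
Theorem~\ref{thm:approx}, which is not needed for Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Let $h=\sgn(f)$ and $0<\beta\le1/2$, and take $\theta,\tau$ from~\eqref{eq:param}.
Lemma~\ref{lem:tree} with error $\beta$ gives a tree of depth
$D\le(d/\beta)^{Cd}$, for an absolute constant $C\ge1$. One of the $N$ given
variables, say $x_j$, is queried with probability at most $D/N$.

Consider a regular leaf that does not fix $x_j$. If $f|_\ell=0$, then $h|_\ell$ is
constant. Otherwise let $F=f|_\ell/\|f|_\ell\|_2$. Flipping $x_j$ can change
$\sgn(F)$ only if $|F|\le2|\partial_jF|$. By Lemma~\ref{lem:anti} and Markov's
inequality, this has probability at most
$$
\Pr[|F|\le\theta]+\Pr[2|\partial_jF|>\theta]\le2\beta+4\tau/\theta^2\le3\beta .
$$
Therefore $\Inf_j(h)\le4\beta+D/N$, while
$\sigma\le\Inf_j(g)\le\Inf_j(h)+2\Pr_U[g\ne h]$. Take $c=1/(2C)$ and
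$\beta=dN^{-c/d}$. If $\beta>1/2$ the theorem is trivial. Otherwise
$D/N\le N^{-1/2}\le\beta$, and so $\Pr_U[g\ne h]\ge(\sigma-5\beta)/2$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:tree}}\label{sub:tree}

We may assume that $\|f\|_2=1$. Let $L=\lceil2d/\tau\rceil$ and grow a tree
greedily. At a node $v$ of depth less than $L$ where $f|_v$ is not regular, query a
variable with $\Inf_j(f|_v)>\tau\|f|_v\|_2^2$.

The query removes the influence of $x_j$ and preserves each of the other
influences on average. So $I(f|_v)$ exceeds its average over the two children by
at least $\tau\|f|_v\|_2^2$. Multiply by $2^{-\depth(v)}$ and sum over the internal
nodes. The sum telescopes, and we get
$$
d\ \ge\ I(f)\ \ge\ \tau\sum_{v\text{ internal}}2^{-\depth(v)}\|f|_v\|_2^2
\ =\ \tau\,\E_U[f(x)^2\,Q(x)],
$$
where $Q(x)$ is the number of queries made on $x$. Let $R$ be the set of inputs
that reach a regular leaf. Outside $R$ we have $Q=L$, so
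$\E_U[f^21_R]\ge1-d/(\tau L)\ge1/2$. By Cauchy--Schwarz and~\eqref{eq:hc3},
$$
1/4\le\E_U[f^4]\Pr_U[R]\le9^d\Pr_U[R].
$$
Now repeat the construction below every leaf that is not regular. After
$\lceil4\cdot9^d\ln(1/\eps)\rceil$ rounds, such leaves have total probability at
most $\eps$. \qed

\section{Fooling thresholds of arbitrary polynomials}\label{sec:fool}

We now prove the main result.

\begin{thm*}[Theorem~\ref{thm:main}, restated]
Let $d\ge1$ and $0<\eps\le1/2$. Every degree-$d$ PTF on $\cube$ is $\eps$-fooled
by $k$-wise independence for $k=(d/\eps)^{O(d)}$.
\end{thm*}

The main lemma says that bounded independence fools resolvents. It makes no
assumption on the influences.

\begin{lem}\label{lem:resolvent}
For $d\ge1$ and $0<\eta<1$ there is $k_0=O(d^2\eta^{-2}\log(2d/\eta))$ such that
the following holds. If $f$ is a real polynomial of degree at most $d$ with
$\|f\|_2=1$, and $K$ is $k_0$-wise independent, then for all $s>0$,
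$$
\Bigl|\E_K\frac1{f-\ii s}-\E_U\frac1{f-\ii s}\Bigr|\le\frac{2\eta}{s^2}.
$$
\end{lem}

We prove it in Subsection~\ref{sub:resolvent}, after deriving the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\beta=\eps^2/16$, take $\theta,\tau$ from~\eqref{eq:param}, and take $k_0$
from Lemma~\ref{lem:resolvent} with $\eta=\beta\theta/2$. Then
$k_0\le(d/\eps)^{O(d)}$. Our smooth version of the sign is
$$
\psi(u)=\frac2\pi\arctan\frac u\theta
=\frac2\pi\int_\theta^\infty\mathrm{Re}\,\frac1{u-\ii s}\,ds .
$$
For $u\ne0$ and $\phi=\arctan(\theta/|u|)$ we have
\begin{equation}\label{eq:sign}
|\sgn(u)-\psi(u)|=\frac2\pi\phi\le\sin\phi=\sqrt{b_\theta(u)}.
\end{equation}
At $u=0$ both ends of~\eqref{eq:sign} equal $1$.

Suppose first that $f$ is $\tau$-regular and that $K$ is $k_0$-wise independent.
The zero polynomial is fooled exactly, so we may assume that $\|f\|_2=1$.
Integrating Lemma~\ref{lem:resolvent} over $s\ge\theta$ gives
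$$
|\E_K\psi(f)-\E_U\psi(f)|\le2\eta/\theta=\beta .
$$
By Lemma~\ref{lem:anti} we have $\E_Ub_\theta(f)\le\beta$. Hence
Lemma~\ref{lem:resolvent} at $s=\theta$ gives
$\E_Kb_\theta(f)\le\beta+2\eta/\theta=2\beta$. By~\eqref{eq:sign} and Jensen's
inequality,
$$
|\E_K\sgn(f)-\E_U\sgn(f)|\le\sqrt{2\beta}+\beta+\sqrt\beta\le4\sqrt\beta=\eps .
$$
So the two probabilities of $\sgn(f)=1$ differ by at most $\eps/2$.

For a general $f$, take the tree of Lemma~\ref{lem:tree} with error $\eps/2$. Its
depth is $D\le(d/\eps)^{O(d)}$. Let $K$ be $(k_0+D)$-wise independent and condition
on the leaf. The error is at most $\eps/2$ at each regular leaf, and the other
leaves have total probability at most $\eps/2$ under both $K$ and $U$. Thus
$k=k_0+D$ suffices.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:resolvent}}\label{sub:resolvent}

Write $z=\ii s$ and $r=1/(f-z)$. Set
$$
\delta=\frac{\eta^2}{8d},\qquad \rho=1-\delta,\qquad M=(4/\delta)^{d/2},\qquad
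t=\Bigl\lceil\frac2\delta\ln\frac{4M}\eta\Bigr\rceil,\qquad k_0=2(t+d).
$$
Split the multilinear expansion of $r$ as $r_0+r_1$, where $r_0$ collects the terms
of degree at most $t$. Let $q=T_\rho r_0$ and $w=1-(f-z)q$. Both $q$ and $|w|^2$
have degree at most $k_0$, so each has the same mean under $K$ as under $U$.
By~\eqref{eq:key} and Cauchy--Schwarz,
$$
|\E_Kr-\E_Ur|\le\E_K|r-q|+\E_U|r-q|\le2\|w\|_2/s .
$$
It remains to prove that $\|w\|_2\le\eta/s$. We have
$$
w=\bigl(1-(f-z)T_\rho r\bigr)+(f-z)T_\rho r_1,
$$
and we bound the norm of each summand by $\eta/(2s)$.

With $y$ as in the definition of $T_\rho$, the value of the first summand at $x$
is $\E_y\bigl[\frac{f(y)-f(x)}{f(y)-z}\bigr]$. Its squared norm is therefore at most
$$
\frac{\E_{x,y}[(f(y)-f(x))^2]}{s^2}
=\frac2{s^2}\sum_S(1-\rho^{|S|})\hat f(S)^2
\le\frac{2d\delta}{s^2}=\Bigl(\frac\eta{2s}\Bigr)^2 .
$$

For the second summand, apply H\"older's inequality with $p_1=2(1+\rho)/\delta$ and
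$p_2=1+1/\rho$, which satisfy $1/p_1+1/p_2=1/2$. By~\eqref{eq:hc2}
and~\eqref{eq:hc1},
$$
\|f-z\|_{p_1}\le M+s,\qquad
\|T_\rho r_1\|_{p_2}\le\|T_{\sqrt\rho}\,r_1\|_2\le\rho^{t/2}\|r_1\|_2 .
$$
Since $r_1$ is an orthogonal projection of $r$ that ignores the constant term, we
have both
$$
\|r_1\|_2\le\|r\|_2\le\frac1s
\qquad\text{and}\qquad
\|r_1\|_2\le\Bigl\|r+\frac1z\Bigr\|_2=\Bigl\|\frac{f}{z(f-z)}\Bigr\|_2\le\frac1{s^2}.
$$
Hence $(M+s)\|r_1\|_2\le(M+1)/s$, and the second summand has norm at most
$2Me^{-\delta t/2}/s\le\eta/(2s)$. \qed

\end{document}
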